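\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Homeop}{\operatorname{Homeo}_+}
\newcommand{\PSL}{\operatorname{PSL}_2}
\newcommand{\Val}{\operatorname{Val}}
\newcommand{\opi}[2]{(#1,#2)_{S^1}}
\newcommand{\cldi}[2]{[#1,#2]_{S^1}}
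\newcommand{\ol}[1]{\overline{#1}}

\title{Splittings of groups acting on the circle with at most two fixed points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A subgroup of $\Homeop(S^1)$ has at most two fixed points if no non-trivial element fixes three points. We prove that a finitely generated minimal group with this property is conjugate into $\PSL(\RR)$ or splits over an abelian subgroup, as an amalgamated product or an HNN extension. This is a corrected form of a conjecture of Bonatti, and we show by examples that neither finite generation nor the HNN alternative can be omitted. As a consequence, closed hyperbolic three-manifold groups have no hyperbolic-like action on the circle, as conjectured by Frankel.
\end{abstract}

\maketitle

\section{Introduction}

A subgroup $G$ of the group $\Homeop(S^1)$ of orientation-preserving circle homeomorphisms \emph{has at most two fixed points} if the identity is its only element that fixes three points. It is \emph{hyperbolic-like} if, moreover, each non-trivial element has an attracting and a repelling fixed point. An action is hyperbolic-like if it is faithful and has hyperbolic-like image.

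The model is $\PSL(\RR)$. Up to conjugacy, its subgroups are characterized by the limiting behavior of sequences of elements \cites{}\cite{Tuk88,Hin90,Gab92,CJ94}. They are not characterized by fixed points: Kova\v{c}evi\'c \cite{Kov99} constructed minimal groups which are not conjugate into $\PSL(\RR)$, although each of their elements is. Her examples, and the larger family built by Carnevale \cite{Car22,Car26}, come from blow-ups and ping-pong. Bonatti predicted that the resulting algebraic structure is always present; see \cite[Conjecture 1.12]{Car22} and \cite{KT25}.

\begin{conj}[Bonatti]\label{Conj:Bonatti}
A minimal subgroup of $\Homeop(S^1)$ with at most two fixed points is semi-conjugate to a subgroup of $\PSL(\RR)$, or is an amalgamated product over an abelian subgroup.
\end{conj}

A second problem comes from the work of Frankel on quasigeodesic flows \cite{Fra13,Fra18}. We state it in the form recorded in \cite{KT25}.

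\begin{conj}[Frankel]\label{Conj:Frankel}
The fundamental group of a closed hyperbolic three-manifold has no hyperbolic-like action on the circle.
\end{conj}

Two cases of Conjecture \ref{Conj:Bonatti} were known. Bonatti, Carnevale, and Triestino \cite{BCT24} proved that non-elementary groups with at most two fixed points which are not locally discrete are conjugate into $\PSL(\RR)$. Kim and Triestino \cite{KT25} found explicit ping-pong partitions for any two distinct non-cyclic point stabilizers in a hyperbolic-like group. They deduced that a non-abelian hyperbolic-like group generated by two non-cyclic abelian subgroups is their free product.

In this paper we obtain a splitting for all finitely generated groups, with no assumption on generators or stabilizers, and without requiring the group to be hyperbolic-like. The splitting may be an HNN extension. We also show that Conjecture \ref{Conj:Bonatti}, read literally, is false: it fails for infinitely generated groups, and HNN extensions have to be allowed. The precise statements are in the next section. For hyperbolic-like groups they give the following.

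\begin{cor}\label{Cor:main}
Every non-abelian finitely generated hyperbolic-like group splits over an abelian subgroup. In particular, the fundamental group of a closed hyperbolic manifold of dimension at least three has no hyperbolic-like action on the circle, and Conjecture \ref{Conj:Frankel} holds.
\end{cor}

Our argument does not use the ping-pong partitions of \cite{KT25}, nor does it reprove their existence. We do complete their classification, by showing that the non-geometric partitions, whose occurrence was left open there, are realized.

\section{Statement of the main results}

\subsection{Basic notation}

\subsubsection{Topology of $S^1$}
The circle has length $1$. We write $x_1<\dots<x_n$ when these points are distinct and occur in this counterclockwise order. The open and closed counterclockwise intervals from $x$ to $y$ are $\opi{x}{y}$ and $\cldi{x}{y}$. Intervals are always non-empty proper subsets. A \emph{gap} of a closed set is a component of its complement.

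A \emph{chord} is a two-point subset of $S^1$, and its \emph{sides} are its two gaps. Two chords are \emph{linked} if one of them meets both sides of the other. A \emph{lamination} is a non-empty closed subset of the space of chords whose elements, called \emph{leaves}, are pairwise unlinked. Linking is an open condition, so the closure of a non-empty family of pairwise unlinked chords is a lamination. We write $\Omega=\{(x,y)\in S^1\times S^1:x\ne y\}$ for the space of oriented chords.

\subsubsection{Group actions}
A non-empty closed invariant set is \emph{minimal} if each of its orbits is dense in it, and $G\le\Homeop(S^1)$ is minimal if $S^1$ is. A semi-conjugacy defined on a minimal action is injective, so in Conjecture \ref{Conj:Bonatti} one may read ``conjugate'' for ``semi-conjugate''.

If $G$ has no finite orbit, it has a unique minimal set in $S^1$, which is the circle or a Cantor set \cite[Proposition 5.6]{Ghy01}. Collapsing the closure of each gap gives a minimal action on a circle, the \emph{minimal model} of $G$. The preimage of a fixed point contains a fixed point. Hence, if $G$ has at most two fixed points, its minimal model is faithful and has at most two fixed points.

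A group \emph{splits over} a subgroup $C$ if it is an amalgamated product $A*_CB$ with $A\ne C\ne B$, or an HNN extension $A*_C$.

\subsection{Results}
The first result is dynamical.

\begin{thmA}[invariant laminations]\label{Thm:lam}
Let $G\le\Homeop(S^1)$ be finitely generated and minimal, with at most two fixed points. If $G$ is not conjugate into $\PSL(\RR)$, then $G$ preserves a lamination.
\end{thmA}

It is proved in Section \ref{Sec:lam}. In Section \ref{Sec:trees} we turn the lamination into a tree.

\begin{thmA}[splittings]\label{Thm:split}
Let $G\le\Homeop(S^1)$ be finitely generated and minimal, with at most two fixed points. If $G$ is not conjugate into $\PSL(\RR)$, then $G$ splits over an abelian subgroup.
\end{thmA}

Passing to the minimal model, one sees that a finitely generated group with at most two fixed points and no finite orbit is semi-conjugate to a subgroup of $\PSL(\RR)$ or splits over an abelian subgroup. Both differences between Theorem \ref{Thm:split} and Conjecture \ref{Conj:Bonatti} are necessary.

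\begin{thmA}[sharpness]\label{Thm:sharp}
There are minimal subgroups $G_1,G_2\le\Homeop(S^1)$ with at most two fixed points, not conjugate into $\PSL(\RR)$, such that:
\begin{enumerate}
\item $G_1$ is countable and does not split over any subgroup;
\item $G_2\cong\langle c,t\mid [c,t]^4\rangle$, and $G_2$ is not an amalgamated product over an abelian subgroup.
\end{enumerate}
\end{thmA}

For the last result, let $H$ and $K$ be non-cyclic point stabilizers in a hyperbolic-like group, whose fixed point sets are disjoint and unlinked. Kim and Triestino \cite{KT25} show that they admit either a \emph{geometric} ping-pong partition, or a non-geometric one made of four intervals. A geometric partition is a pair of disjoint intervals $U_H$ and $U_K$, containing the fixed points of $H$ and $K$ respectively, such that non-trivial elements of $H$ map $U_K$ into $U_H$ and non-trivial elements of $K$ map $U_H$ into $U_K$.

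\begin{thmA}[non-geometric ping-pong]\label{Thm:nongeom}
There is a hyperbolic-like group $H*K$, with $H\cong K\cong\ZZ^2$, such that the fixed point sets of $H$ and $K$ are disjoint and unlinked, and $H$ and $K$ admit no geometric ping-pong partition.
\end{thmA}

\subsection{Overall strategy}
If $G$ is not conjugate into $\PSL(\RR)$, some pointwise limit of elements of $G$ collapses two intervals to two different points. We call such a pair of intervals a \emph{pinch} (Section \ref{Sec:pinch}). As in \cite{KT25}, the basic constraint is that no element has two attracting regions. We apply it to pinches that are maximal for inclusion. Either a lamination appears at once, or there is a maximal pinch whose intervals are adjacent. In the latter case, any minimal set of chords onto which the pinch can be collapsed is a lamination (Proposition \ref{Prop:adjacent}). This is the main step.

A discrete lamination is dual to a simplicial tree. Otherwise we reduce to a situation where no element maps a segment of leaves into its interior. The passage from such non-nesting actions to isometric actions on real trees is due to Levitt \cite{Lev98} for finitely presented groups, and was applied to three-manifold groups by Kim \cite{Kim26}. Our groups are only finitely generated, so we build the metric directly, imitating the construction of Haar measure. We conclude with Guirardel's version of the Rips--Sela theory \cite{Gui08}. Theorems \ref{Thm:sharp} and \ref{Thm:nongeom} are proved in the appendix.

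\section{Basic dynamics of groups with at most two fixed points}

In Sections 3 to 6, unless otherwise stated, $G\le\Homeop(S^1)$ is finitely generated and minimal, has at most two fixed points, and is not conjugate into $\PSL(\RR)$.

\begin{lem}\label{Lem:two}
No element of $G$ maps each of two disjoint closed intervals into its own interior.
\end{lem}

\begin{proof}
Such an element is non-trivial and has a fixed point in each of the two intervals. Its inverse maps the closure of each complementary interval into its interior, which gives two more fixed points.
\end{proof}

\begin{lem}\label{Lem:prox}
For every closed interval $L$ and every open interval $U$, there is $g\in G$ with $g(L)\subset U$.
\end{lem}

\begin{proof}
A minimal group which is not conjugate to a group of rotations commutes with a homeomorphism $\theta\in\Homeop(S^1)$ of finite order $k\ge1$, such that the statement holds for the induced action on $S^1/\langle\theta\rangle$; see \cite[\S5.2]{Ghy01}. On this quotient, some $g\in G$ maps a closed interval into its interior, and so has two fixed points. Then $g^k$ is non-trivial and fixes $2k$ points of $S^1$. Hence $k=1$.
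\end{proof}

\begin{lem}\label{Lem:cocompact}
There is a compact set $\Omega_0\subset\Omega$ that meets every $G$-orbit in $\Omega$. Consequently, every non-empty closed invariant set of chords, oriented or not, contains a minimal set.
\end{lem}

\begin{proof}
Fix a finite symmetric generating set. Choose $\delta\in(0,1/2)$ so that each generator maps intervals of length less than $\delta$ to intervals of length less than $1/2$. Let $\Omega_0$ be the set of pairs at distance at least $\delta$. Suppose that the orbit of $(x,y)$ misses $\Omega_0$, and let $I$ be the short side of $\{x,y\}$. By induction on word length, $g(I)$ has length less than $\delta$ for all $g\in G$. This contradicts Lemma \ref{Lem:prox} applied to $S^1\setminus I$. The second assertion follows from compactness and Zorn's lemma.
\end{proof}

A subgroup of $\Homeop(S^1)$ is a \emph{convergence group} if every sequence in it has a subsequence $(g_n)$ which either converges uniformly to a homeomorphism, or converges to a constant locally uniformly on the complement of a point. In the second case the same holds for $(g_n^{-1})$.

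\begin{thm}[\cite{Tuk88,Hin90,Gab92,CJ94}]\label{Thm:conv}
Every convergence subgroup of $\Homeop(S^1)$, discrete or not, is conjugate into $\PSL(\RR)$.
\end{thm}

\section{Pinches}\label{Sec:pinch}

\subsection{Limit maps}
Let $E$ be the closure of $G$ in the space of all maps $S^1\to S^1$, with the topology of pointwise convergence. This is the enveloping semigroup of Ellis: it is compact and closed under composition. Given $\varphi\in E$, choose a net $g_\alpha\to\varphi$ in $G$ such that $g_\alpha^{-1}$ also converges. We denote the limit of $g_\alpha^{-1}$ by $\varphi^*\in E$, and call it a \emph{reverse} of $\varphi$. We will use three facts.
\begin{itemize}
\item[(E1)] If $M\subset\Omega$ is closed and invariant, $(x,y)\in M$ and $\varphi(x)\neq\varphi(y)$, then $(\varphi(x),\varphi(y))\in M$.
\item[(E2)] If $\varphi(x)=\varphi(x')\ne\varphi(y)$, then $\varphi$ is constant on the closed interval bounded by $x$ and $x'$ that does not contain $y$, and $g_\alpha$ converges uniformly on it.
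\item[(E3)] If $\varphi(x)\ne\varphi(x')$, then $\varphi^*$ maps $\opi{\varphi(x)}{\varphi(x')}$ into $\cldi{x}{x'}$.
\end{itemize}
The first is clear. For (E2), the image of the interval under $g_\alpha$ has both endpoints close to $\varphi(x)$ and avoids $g_\alpha(y)$, so it is short. For (E3), each point of $\opi{\varphi(x)}{\varphi(x')}$ eventually lies in $g_\alpha(\opi{x}{x'})$.

\begin{defn}
A \emph{pinch} is a pair $(I,J)$ of open intervals such that some $\varphi\in E$ is constant on $I$ and on $J$, with different values $a$ and $b$. We say that $\varphi$ \emph{realizes} the pinch \emph{with value} $(a,b)$, and we write $\Val(I,J)\subset\Omega$ for the set of all values. Pinches are ordered by inclusion of both intervals.
\end{defn}

The two intervals of a pinch are disjoint. The set $\Val(I,J)$ is invariant, and it is closed in $\Omega$ because $E$ is compact.

\begin{prop}\label{Prop:exists}
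There is a pinch.
\end{prop}

\begin{proof}
Assume that there is none. We show that $G$ is a convergence group, contradicting Theorem \ref{Thm:conv}. By Helly's selection theorem, every sequence in $G$ has a subsequence such that $g_n\to\varphi$ and $g_n^{-1}\to\varphi^*$ pointwise. Note that if $\varphi$ is injective near a point $x$ and discontinuous at $x$, then by (E3) the map $\varphi^*$ equals $x$ on the open interval between the one-sided limits of $\varphi$ at $x$.

Suppose first that neither $\varphi$ nor $\varphi^*$ is constant on an open interval. Then $\varphi$ is injective by (E2), and continuous by the previous remark. So it is a homeomorphism, and the convergence is uniform by monotonicity.

Otherwise, after possibly inverting the sequence, $\varphi$ takes a constant value $a$ on an open interval $I$. The set $F=\varphi^{-1}(a)$ is connected by (E2). Suppose that $F$ is dense. For a closed interval $L$ not containing $a$, the interval $g_n^{-1}(L)$ eventually avoids any given finite subset of $F$, so its length tends to $0$. Hence $g_n^{-1}$ converges to a constant locally uniformly on $S^1\setminus\{a\}$, as required.

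It remains to exclude that $\ol F$ is a closed interval. In this case, since there is no pinch, $\varphi$ is injective on $S^1\setminus\ol F$. It has at most one discontinuity there, because otherwise $\varphi^*$ would realize a pinch. So $\varphi$ maps some open interval $L\subset S^1\setminus\ol F$ homeomorphically onto an open interval $L'$, with $a\notin L'$. Choose $k\in G$ with $k(\ol F)\subset L'$. Then $\varphi k^{-1}\varphi\in E$ equals $a$ on the open interval $L\cap\varphi^{-1}(k(I))$, and equals $\varphi(k^{-1}(a))\ne a$ on $I$. This is a pinch.
\end{proof}

\subsection{Maximal pinches}

\begin{lem}\label{Lem:noreturn}
If $(I,J)$ is a pinch, no minimal subset of $\Omega$ meets $I\times J$.
\end{lem}

\begin{proof}
Suppose that a minimal set $M$ contains $(x,y)\in I\times J$. By (E1), $M$ meets $\Val(I,J)$, so $M\subset\Val(I,J)$. Thus the pinch is realized with value $(x,y)$. Choose closed intervals in $I$ and $J$ which are neighborhoods of $x$ and $y$. By (E2), some element of $G$ maps each of them into its interior. This contradicts Lemma \ref{Lem:two}.
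\end{proof}

\begin{lem}\label{Lem:zorn}
Every pinch is contained in a maximal pinch.
\end{lem}

\begin{proof}
Given a chain of pinches, consider for each of them the set of maps in $E$ that realize it with value in $\Omega_0$. These sets are compact and nested, and they are non-empty by Lemma \ref{Lem:cocompact}. A map in their intersection realizes the union of the chain. Zorn's lemma applies.
\end{proof}

The next lemma explains how maximality is used. It holds equally with the roles of $I$ and $J$ exchanged.

\begin{lem}\label{Lem:key}
Let $(I,J)$ be a maximal pinch, with $I=\opi{i_-}{i_+}$, and let $\varphi$ realize it with value $(a,b)$.
\begin{enumerate}
\item We have $\varphi(x)\ne a$ for every $x\notin\ol I$.
\item Suppose that $\chi\in E$ is constant on an open interval $U=\opi{u_-}{u_+}$ containing $a$, and that $\chi(a)\ne\chi(b)$. Then $\varphi^*$ equals $i_-$ on $\opi{u_-}{a}$, and equals $i_+$ on $\opi{a}{u_+}$.
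\end{enumerate}
\end{lem}

\begin{proof}
If (1) fails, (E2) shows that $\varphi$ is constant on an open interval strictly containing $I$, contradicting maximality.

For (2), note that $\chi\varphi$ also realizes $(I,J)$. Applying (1) to it, we get $\varphi(x')\notin U$ for every $x'\notin\ol I$. Let $z\in\opi{u_-}{a}$. For all $x'\notin\ol I$ and $x\in I$ we have $z\in\opi{\varphi(x')}{\varphi(x)}$, and so $\varphi^*(z)\in\cldi{x'}{x}$ by (E3). The intersection of all these intervals is $\{i_-\}$. The argument for $\opi{a}{u_+}$ is symmetric.
\end{proof}

\section{Invariant laminations}\label{Sec:lam}

In this section we prove Theorem \ref{Thm:lam}. A pinch is \emph{adjacent} if it has the form $(\opi{b_1}{a},\opi{a}{b_2})$; we allow $b_1=b_2$. A pinch containing an adjacent pinch is adjacent, since its intervals are disjoint.

\begin{prop}\label{Prop:adjacent}
Let $(I,J)$ be a maximal adjacent pinch, and let $M\subset\Val(I,J)$ be a minimal set. Then the chords in $M$ are pairwise unlinked.
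\end{prop}

\begin{proof}
Write $I=\opi{b_1}{a}$ and $J=\opi{a}{b_2}$. For each $c=(u,v)\in M$, choose $\varphi_c\in E$ realizing the pinch with value $c$, and a reverse $\varphi_c^*$. Applying (E3) to a point of $I$ and a point of $J$, in both orders, we obtain
\begin{equation}\label{Eqn:flat}
\varphi_c^*=a\ \text{ on }\opi{u}{v},\qquad \varphi_c^*(z)\ne a\ \text{ for all }z\in\opi{v}{u}.
\end{equation}
For $c_0=(u_0,v_0)$ and $c=(u,v)$ in $M$, write $c_0\prec c$ if $u_0<u<v_0<v$. We then call $c_0$ a \emph{predecessor} of $c$, and $c$ a \emph{successor} of $c_0$. Two elements of $M$ are linked exactly when one is a predecessor of the other.

\smallskip
\noindent\emph{Claim. All predecessors of an element of $M$ have the same first coordinate, and all its successors have the same second coordinate.}

\smallskip
Let $c_0\prec c$. By \eqref{Eqn:flat}, the map $\varphi_{c_0}^*$ is constant on $\opi{u_0}{v_0}$, which contains $u$, and it takes a different value at $v$. Lemma \ref{Lem:key}(2), applied to $\varphi_c$ with $\chi=\varphi_{c_0}^*$, shows that $\varphi_c^*=b_1$ on $\opi{u_0}{u}$. Together with \eqref{Eqn:flat}, this shows that $(\opi{u_0}{u},\opi{u}{v})$ is a pinch. Suppose that $c$ has another predecessor $(u_1,v_1)$ with $u_1\ne u_0$. After exchanging the two predecessors if necessary, we have $(u_1,v_1)\in\opi{u_0}{u}\times\opi{u}{v}$. This contradicts Lemma \ref{Lem:noreturn}.

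Similarly, apply Lemma \ref{Lem:key}(2) to the interval $J$ and the map $\varphi_{c_0}$, with $\chi=\varphi_c^*$ and $U=\opi{u}{v}$. It gives $\varphi_{c_0}^*=b_2$ on $\opi{v_0}{v}$, so $(\opi{u_0}{v_0},\opi{v_0}{v})$ is a pinch. By Lemma \ref{Lem:noreturn}, no successor of $c_0$ has its second coordinate in $\opi{v_0}{v}$. This proves the claim.

\smallskip
Now suppose that $c_0\prec c$ for some $c_0,c\in M$. The relation $\prec$ is open and invariant, so by minimality every element of $M$ has a predecessor and a successor. Every element therefore has a neighborhood in $M$ consisting of predecessors of one fixed element, and of successors of another. By the claim, both coordinates are constant on this neighborhood. Hence $M$ is discrete.

Set $\chi=\varphi_{c_0}^*$, and take a net $g_\alpha\to\chi$ in $G$. Since $\chi(u)\neq\chi(v)$, (E1) gives $\chi(c)\in M$. By discreteness, $g_\alpha(c)=\chi(c)$ for all large $\alpha$. Then $g_\alpha(c_0)$ is a predecessor of $\chi(c)$, so by the claim $g_\alpha(u_0)$ does not depend on $\alpha$ either. The elements $g_\alpha$ thus eventually agree at the three points $u_0,u,v$, and so they are eventually equal. This is impossible, because $\chi$ is constant on an interval.
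\end{proof}

We also need a standard observation on families of chords.

\begin{lem}\label{Lem:unlinked}
Let $\alpha$ and $\beta$ be chords such that no translate of $\alpha$ is linked with $\beta$. Then $G$ preserves a lamination.
\end{lem}

\begin{proof}
Make the orbit of $\alpha$ into a graph by joining linked chords. Let $\cA$ be the component of $\alpha$, and let $X\subset S^1$ be the closure of the union of the chords in $\cA$. If a chord $\eta$ is linked with no element of $\cA$, then by connectedness $X$ lies in the closure of one side of $\eta$. In particular, $\eta$ is linked with no chord contained in $X$.

Taking $\eta=\beta$, we see that $X$ has a gap. Let $\gamma$ be the chord bounding this gap, and let $g\in G$. If $g\cA=\cA$, then $g\gamma$ also bounds a gap of $X$, so it is not linked with $\gamma$. If $g\cA\neq\cA$, no element of $g\cA$ is linked with an element of $\cA$, and hence none is linked with $\gamma$. Applying the observation to $g\cA$ and $\eta=\gamma$, we find again that $\gamma$ and $g\gamma$ are unlinked. The closure of the orbit of $\gamma$ is an invariant lamination.
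\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:lam}]
By Proposition \ref{Prop:exists} and Lemma \ref{Lem:zorn}, there is a maximal pinch $(I,J)$. Let $\varphi$ realize it with value $(a,b)$. If no translate of $\{a,b\}$ is linked with $\partial I$, we conclude by Lemma \ref{Lem:unlinked}.

Otherwise, after composing $\varphi$ with an element of $G$, one of $a,b$ lies in $I$ and the other lies outside $\ol I$. Then $\varphi(a)\ne\varphi(b)$ by Lemma \ref{Lem:key}(1). Apply Lemma \ref{Lem:key}(2) with $\chi=\varphi$ and $U=I$, to the pinch $(I,J)$ if $a\in I$, and to $(J,I)$ if $b\in I$. In both cases $\varphi^*$ realizes an adjacent pinch. This is contained in a maximal adjacent pinch, whose set of values contains a minimal set by Lemma \ref{Lem:cocompact}. Proposition \ref{Prop:adjacent} now gives an invariant lamination.
\end{proof}

\section{Actions on trees}\label{Sec:trees}

Let $\cL$ be a $G$-invariant lamination. The \emph{outer sides} of two distinct leaves $\ell,m$ are the side of $\ell$ disjoint from $m$ and the side of $m$ disjoint from $\ell$. The complement of the outer sides has two components. The \emph{segment} $[\ell,m]$ is the set of leaves with one endpoint in each of them. It is compact, and linearly ordered from $\ell$ to $m$.

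The set $(\ell,m)=[\ell,m]\setminus\{\ell,m\}$ consists of the leaves that separate $\ell$ from $m$. It is open in $\cL$, since a chord close to one of its elements and meeting an outer side would be linked with $\ell$ or $m$. We call the segment \emph{thick} if $(\ell,m)\ne\varnothing$.

\begin{lem}\label{Lem:hyp}
There are $\ell\in\cL$ and $g\in G$ such that $[\ell,g\ell]$ is thick and $g^n\ell\in(\ell,g^{n+1}\ell)$ for all $n\ge1$.
\end{lem}

\begin{proof}
Let $U$ be a side of a leaf $\ell$. Since $G$ is minimal, some leaf has an endpoint in $U$, and so has a side $V\subsetneq U$. Take $g$ with $g(\ol U)\subset V$, by Lemma \ref{Lem:prox}.
\end{proof}

\subsection{The discrete case}

\begin{prop}\label{Prop:discrete}
If $\cL$ is discrete and consists of one orbit, then $G$ splits over an abelian subgroup.
\end{prop}

\begin{proof}
The leaves span a locally finite family of disjoint geodesics in $\HH^2$. Its dual tree depends only on the circular order of the endpoints, so $G$ acts on it, transitively on edges. There is no global fixed point, by Lemma \ref{Lem:hyp}. Subdivide the edges if there is an inversion. The quotient graph then has one edge, and the edge group fixes both endpoints of a leaf. This group acts freely and faithfully on a side of the leaf, so it is abelian by H\"older's theorem; see \cite{Ghy01}.
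\end{proof}

\begin{prop}\label{Prop:fan}
Suppose that $\cL$ is minimal, has no isolated leaf, and contains three leaves with a common endpoint. Then $G$ preserves a discrete lamination consisting of one orbit.
\end{prop}

\begin{proof}
Let $z$ be the common endpoint. The middle one of the three leaves has a neighborhood in $\cL$ whose elements all contain $z$. By minimality, every leaf $\ell$ has a neighborhood whose elements share an endpoint. This endpoint $\zeta(\ell)$ is unique, because $\ell$ is not isolated. The map $\zeta$ is equivariant and locally constant.

Let $Y$ be the set of $y$ such that $\{z,y\}\in\cL$ and $\zeta(\{z,y\})=z$. It is an infinite closed subset of the line $S^1\setminus\{z\}$. It has empty interior: otherwise its interior would contain a translate of $z$, and a leaf through this translate which does not contain $z$ would be linked with some leaf $\{z,y\}$. So $Y$ has a gap $U$ in this line with endpoints $y_1,y_2\in Y$. No leaf joins $z$ to a point $y\in U$, since such a leaf would be the middle one of three, forcing $y\in Y$. Hence a leaf that meets $U$ is contained in $\ol U$. In particular, $\gamma=\{y_1,y_2\}$ is linked with no leaf.

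Suppose that $g\gamma$ is linked with $\gamma$. As it is not linked with $\{z,y_1\}$ or $\{z,y_2\}$, we must have $g\gamma=\{z,y\}$ with $y\in U$. Then $\{g(z),y\}$ and $\{g(z),z\}$ are leaves on which $\zeta$ equals $g(z)$. The first one gives $g(z)\in\ol U$, and the second then gives $g(z)=y_i$ for some $i$. This contradicts $\zeta(\{z,y_i\})=z$. So the translates of $\gamma$ are pairwise unlinked.

Finally, suppose that distinct translates $g_n\gamma$ converge to a chord. Along a subsequence, $g_n\{z,y_i\}$ converges to a leaf for some $i$. Since $\zeta$ is locally constant, $g_n(z)$ is eventually constant, and we may assume $g_n(z)=z$. The intervals $g_n(U)$ are then distinct gaps of $Y$, so their lengths tend to $0$, a contradiction. The orbit of $\gamma$ is therefore closed and discrete.
\end{proof}

\subsection{The non-discrete case}

\begin{prop}\label{Prop:real}
Suppose that $\cL$ is minimal, has no isolated leaf, and that no three leaves share an endpoint. Then $G$ acts by isometries on a real tree, with trivial pointwise stabilizers of non-degenerate arcs, and with a hyperbolic element.
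\end{prop}

\begin{proof}
\emph{Step 1: no $g\in G$ maps a segment $[\ell,m]$ into $(\ell,m)$.}
Suppose that $g$ does, and let $U,V$ be the outer sides of $\ell,m$. Their closures are disjoint, since otherwise $\ell$, $g\ell$ and $m$ would share an endpoint. We have $U\subsetneq g^2(U)\subsetneq g^4(U)$. As three leaves cannot share an endpoint, $\ol U\subset g^4(U)$. Likewise $\ol V\subset g^4(V)$. Thus $g^{-4}$ contradicts Lemma \ref{Lem:two}.

\smallskip
\emph{Step 2: an invariant length.}
By a \emph{convex set} we mean an order-convex subset of a segment. For a thick segment $\sigma=[\ell,m]$ and a convex set $A$, let $N_\sigma(A)$ be the largest number of pairwise disjoint translates of $\sigma$ contained in $A$. This number is finite. Indeed, otherwise a sequence of translates of $\sigma$ would shrink to a single leaf. Some translate of this leaf lies in the open set $(\ell,m)$, so some translate of $\sigma$ would too, contradicting Step 1.

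If $A$ is the disjoint union of convex sets $A_1$ and $A_2$, at most one member of a disjoint family of segments in $A$ meets both. Hence
\begin{equation}\label{Eqn:add}
0\le N_\sigma(A)-N_\sigma(A_1)-N_\sigma(A_2)\le1.
\end{equation}
Let $\tau$ be a thick segment. By minimality and compactness, any segment $A$ is covered by finitely many translates of $\tau$. Cutting $A$ accordingly into convex sets and using \eqref{Eqn:add}, we find $k=k(A,\tau)$, independent of $\sigma$, such that
\begin{equation}\label{Eqn:cover}
N_\sigma(A)\le k\,(N_\sigma(\tau)+1).
\end{equation}
Moreover, the orbit of any leaf $m$ meets the interior of $\tau$ in an infinite set, because $\cL$ is minimal without isolated leaves. If $m_n\ne m$ are leaves tending to $m$, the segments $[m_n,m]$ shrink to $m$, and so
\begin{equation}\label{Eqn:pack}
N_{[m_n,m]}(\tau)\longrightarrow\infty
\end{equation}
whenever these segments are thick.

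Fix a thick segment $\tau_0$, thick segments $\sigma_n=[m_n,m]$ with $m_n\to m$, and a non-principal ultrafilter $\omega$. For a convex set $A$, define
\[
\mu(A)=\lim_\omega\frac{N_{\sigma_n}(A)}{N_{\sigma_n}(\tau_0)}.
\]
The function $\mu$ is $G$-invariant and monotone, and it vanishes on finite sets. By \eqref{Eqn:add} and \eqref{Eqn:pack}, it is finitely additive. By \eqref{Eqn:cover}, it is finite, and positive on thick segments. Finally, if leaves $\ell_n\neq\ell$ tend to $\ell$, then $\mu([\ell_n,\ell])\to0$. Indeed, either $[\ell_n,\ell]$ is not thick and has length $0$, or $\mu([\ell_n,\ell])\le\mu(\tau_0)/N_{[\ell_n,\ell]}(\tau_0)$, and \eqref{Eqn:pack} applies.

\smallskip
\emph{Step 3: the tree.}
Set $d(\ell,m)=\mu([\ell,m])$ and $d(\ell,\ell)=0$. Consider four leaves $\ell_1,\dots,\ell_4$. Every other leaf divides them according to the side on which they lie. For a partition $P$ of $\{1,2,3,4\}$ into two non-empty parts, the leaves inducing $P$ form a convex set $A_P$, possibly empty. Up to finitely many leaves, $[\ell_i,\ell_j]$ is the disjoint union of those $A_P$ for which $P$ separates $i$ from $j$. Hence
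\[
d(\ell_i,\ell_j)=\sum_{P\text{ separates }i,j}\mu(A_P).
\]
Leaves are unlinked, so at most one of the three partitions into two pairs occurs. Thus $d$ is a pseudo-metric satisfying the four-point condition. It follows that there are a real tree $T$ with an isometric action of $G$, and an equivariant distance-preserving map $\pi\colon\cL\to T$ whose image spans $T$; see \cite[Theorem 2.4.4]{Chi01}. The element given by Lemma \ref{Lem:hyp} satisfies $d(\ell,g^n\ell)=n\,d(\ell,g\ell)>0$, so it is hyperbolic.

\smallskip
\emph{Step 4: arc stabilizers.}
On a segment $[\ell,m]$, the function $d(\ell,\cdot)$ is monotone and continuous, and it takes equal values at consecutive leaves. So $\pi$ maps $[\ell,m]$ onto the geodesic from $\pi(\ell)$ to $\pi(m)$. If $g$ fixes a non-degenerate arc of $T$ pointwise, it therefore fixes $\pi(\nu)$ for uncountably many leaves $\nu$ of some segment. All but countably many leaves of a segment are accumulated on both sides. For such a leaf $\nu$, every segment $[\nu,\nu']$ is thick, so $d(\nu,g\nu)=0$ implies $g\nu=\nu$. Thus $g$ preserves two distinct leaves. It preserves their outer sides, so it fixes at least three points and is trivial.
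\end{proof}

\subsection{Splittings}
We use the following case of the main theorem of \cite{Gui08} and of the first corollary stated after it.

\begin{thm}[Guirardel]\label{Thm:Gui}
Let a finitely generated group act isometrically on a real tree $T$, with no global fixed point, no proper invariant subtree, and trivial arc stabilizers. Then $T$ is a line, or the group splits over a cyclic, possibly finite, subgroup.
\end{thm}

\begin{proof}[Proof of Theorem \ref{Thm:split}]
By Theorem \ref{Thm:lam} and Lemma \ref{Lem:cocompact}, there is a minimal invariant lamination $\cL$. If it has an isolated leaf, it is a single discrete orbit, and Proposition \ref{Prop:discrete} applies. If it has no isolated leaf and three leaves share an endpoint, we use Propositions \ref{Prop:fan} and \ref{Prop:discrete}.

In the remaining case, let $T$ be the minimal invariant subtree of the tree from Proposition \ref{Prop:real}. If $T$ were a line, $G$ would embed in the isometry group of $\RR$, since arc stabilizers are trivial. It would be virtually abelian, and so would preserve a probability measure on $S^1$, contradicting Lemma \ref{Lem:prox}. We conclude by Theorem \ref{Thm:Gui}.
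\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:main}]
Let $G$ be any non-abelian finitely generated hyperbolic-like group. Every element has a fixed point, so a finite orbit would be fixed pointwise, and $G$ would be abelian; see \cite[\S3.1]{KT25}. Thus $G$ has a minimal model. If this is not conjugate into $\PSL(\RR)$, Theorem \ref{Thm:split} applies. Otherwise $G$ is isomorphic to a non-elementary subgroup of $\PSL(\RR)$ without elliptic elements. Such a subgroup is discrete \cite[Theorem 8.4.1]{Bea83}. So $G$ is a non-abelian free group or a closed surface group of genus at least two, and it splits over a cyclic subgroup.

Now let $\Gamma$ be the fundamental group of a closed hyperbolic $n$-manifold, with $n\ge3$. Suppose that $\Gamma$ splits over an abelian subgroup $C$. Then $C$ is trivial or infinite cyclic, so $H_{n-1}(C;\ZZ/2)=0$. Each vertex group $A$ has infinite index, so it is the fundamental group of a non-compact aspherical $n$-manifold, and $H_n(A;\ZZ/2)=0$. The Mayer--Vietoris sequence gives $H_n(\Gamma;\ZZ/2)=0$, which is false. Since $\Gamma$ is non-abelian and finitely generated, it has no hyperbolic-like action.
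\end{proof}

\appendix

\section{Examples}

The second and third constructions below use the blow-up and ping-pong method of Kova\v{c}evi\'c \cite{Kov99}; the third is an instance of the product of actions defined by Carnevale \cite{Car26}.

\subsection{A group that does not split}

\begin{proof}[Proof of Theorem \ref{Thm:sharp}(1)]
Let $s,t\in\PSL(\RR)$ be rotations of angles $\pi$ and $2\pi/3$, with centers $o,o'\in\HH^2$ at distance $\delta$. Then $|\operatorname{tr}(st)|=\sqrt3\cosh\delta$. So $st$ has a fixed point on the circle only if $\delta\ge\delta_*$, where $\cosh\delta_*=2/\sqrt3$. For $\delta>\delta_*$, the group $\langle s,t\rangle$ is Fuchsian, and the quotient is a disc with two cone points and a funnel. Any two pairs $(s,t)$ with $\delta>\delta_*$ are conjugate in $\Homeop(S^1)$, by the boundary extension of a lifted bi-Lipschitz map between the quotients.

Set $t'=(ts)t(ts)^{-1}$, a rotation with center $ts(o')$. The triangle with vertices $o,o',ts(o')$ has sides of lengths $\delta$ and $2\delta$ meeting at $o'$ at the obtuse angle $2\pi/3$. Hence
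\begin{equation}\label{Eqn:double}
\text{the centers of $s$ and $t'$ are at distance greater than $2\delta$.}
\end{equation}
Fix $\delta>\delta_*$. There is then $f\in\Homeop(S^1)$ with $fsf^{-1}=s$ and $ftf^{-1}=t'$. The elements $t_n=f^{-n}tf^n$ satisfy
\[
t_n=(t_{n+1}s)\,t_{n+1}\,(t_{n+1}s)^{-1}.
\]
So the groups $\langle s,t_n\rangle=f^{-n}\langle s,t\rangle f^n$ increase with $n$. Their union has at most two fixed points and no finite orbit. Let $G_1$ be its minimal model.

Suppose that $G_1$ is conjugate into $\PSL(\RR)$. Then $s$ and $t_n$ become rotations of orders $2$ and $3$, with centers at some distance $\delta_n$. Since $st_n$ has a fixed point on the circle, $\delta_n\ge\delta_*$ for all $n$. But \eqref{Eqn:double} gives $\delta_n>2\delta_{n+1}$, a contradiction.

Now let $G_1$ act on a simplicial tree without inversions, and let $k_n$ be the distance between the fixed subtrees of $s$ and $t_n$. We claim that $k_n=3k_{n+1}$. This is clear if $k_{n+1}=0$. Otherwise, let $[v,w]$ be the shortest path from the fixed subtree of $s$ to that of $t_{n+1}$. Its first edge is moved by $s$, and its last edge is moved by $t_{n+1}$. So the path through $v$, $w$, $t_{n+1}(v)$, $t_{n+1}s(w)$ is a geodesic of length $3k_{n+1}$. Its initial vertex is fixed by $s$ and its first edge is not; its final vertex is fixed by $t_n$ and its last edge is not. This proves the claim.

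The integers $k_n$ are thus divisible by every power of $3$, and so they vanish. Hence every element of $G_1$ fixes a vertex. The Bass--Serre tree of a splitting always carries a hyperbolic element, so $G_1$ does not split.
\end{proof}

\subsection{A group that splits only as an HNN extension}

\begin{proof}[Proof of Theorem \ref{Thm:sharp}(2)]
Let $A_\lambda\le\PSL(\RR)$ be generated by $c(x)=x+1$ and $d(x)=x/(1-\lambda x)$. For $\lambda=2+\sqrt2$, this is the triangle group of signature $(4,\infty,\infty)$. It has the presentation $\langle c,d\mid(cd)^4\rangle$, and the points $\infty$ and $0$ lie in different orbits, with stabilizers $\langle c\rangle$ and $\langle d\rangle$. By Galois conjugation, the same holds for $A=A_{2-\sqrt2}$. The element $h=cd^2\in A$ has trace $2\sqrt2-2$, whose conjugate is less than $-2$. So $h$ is elliptic of infinite order.

Both $c$ and $d$ move points counterclockwise. Blow up the $A$-orbits of $\infty$ and $0$, and let $P$ and $Q$ be the open intervals inserted at these two points. Let $c$ act on $P$, and $d$ on $Q$, freely and clockwise. The new action of $A$ has at most two fixed points. There is $t\in\Homeop(S^1)$ with
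\[
t(S^1\setminus\ol P)=Q,\qquad t(P)=S^1\setminus\ol Q,\qquad tct^{-1}=d^{-1}.
\]
This defines an action of the HNN extension $\Gamma=\langle A,t\mid tct^{-1}=d^{-1}\rangle=\langle c,t\mid[c,t]^4\rangle$. It has no finite orbit, because $h$ has irrational rotation number. Let $\Lambda$ be its minimal set.

To each oriented edge $e$ of the Bass--Serre tree, associate equivariantly an open interval $I_e$, so that the edges leaving the vertex fixed by $A$ correspond to the $A$-translates of $P$ and $Q$. Opposite edges correspond to the two sides of a chord. Distinct edges with the same origin correspond to intervals with disjoint closures. Hence $\ol{I_{e'}}\subset I_e$ whenever $e'$ follows $e$ in a reduced path.

Let $g\in\Gamma$ be hyperbolic on the tree, and let $e$ be an edge of its axis pointing in the direction of translation, with opposite edge $\bar e$. The fixed points of $g$ on the circle lie in the two sets
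\[
W^+=\bigcap_{n\geq0} g^n(\ol{I_e}),\qquad W^-=\bigcap_{n\geq0} g^{-n}(\ol{I_{\bar e}}),
\]
each of which is a point or a closed interval. For large $n$, the edges $g^ne$ and $g^{-n}\bar e$ point away from any given edge. So $W^\pm$ contains no translate of a point of $\partial P$, and its interior misses $\Lambda$. Thus $g$ has at most two fixed points in the minimal model. The other elements of $\Gamma$ are conjugate into $A$. So the minimal model $G_2$ is isomorphic to $\Gamma$ and has at most two fixed points.

Every point of the circle lies outside $a(\ol Q)$ for some $a\in A$, and is then sent into $P$ by $t^{-1}a^{-1}$. Therefore $P$ meets $\Lambda$ and is not collapsed. Its images under the powers of $h$ are pairwise disjoint, so in the minimal model $h$ is not conjugate to a rotation. Hence $G_2$ is not conjugate into $\PSL(\RR)$.

Finally, $\Gamma$ is the orbifold group of a hyperbolic torus with one cone point, and its abelian subgroups are cyclic. Up to subdivision, every splitting of $\Gamma$ over such a subgroup is dual to a family of disjoint simple closed geodesics \cite[Proposition 5.4]{GL17}. None of these geodesics separates, since a separating simple closed curve bounds a disc with at most one cone point. So the graph of the splitting contains a cycle, and the splitting is not an amalgamated product.
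\end{proof}

\subsection{A non-geometric ping-pong partition}

\begin{proof}[Proof of Theorem \ref{Thm:nongeom}]
Cut the circle at four points into consecutive open intervals $X_1,\dots,X_4$. Let $D\cong\ZZ^2$ be the group of maps $x\mapsto2^m3^nx$ of $\RR\cup\{\infty\}$. Define $H$ by blowing up the $D$-orbits of $1$ and $5$, with $X_1$ and $X_3$ as the intervals inserted at these two points. Define $K$ by blowing up the $D$-orbits of $1$ and $-1$, with $X_2$ and $X_4$ as the intervals inserted at these two points. Both fixed points of $H$ lie in $X_4$, and $K$ has fixed points $q_1\in X_1$ and $q_3\in X_3$.

Each non-trivial element of $H$ maps $\ol{X_1}\cup\ol{X_3}$ into $X_2\cup X_4$. Each non-trivial element of $K$ maps $\ol{X_2}\cup\ol{X_4}$ into a single one of $X_1$, $X_3$. By ping-pong, $G=\langle H,K\rangle$ is the free product $H*K$.

The set $C=S^1\setminus H(X_1\cup X_3)$ is perfect and contains the four cut points. Collapse the closure of each gap of the perfect invariant set $Z=\ol{G(C)}$. This gives an action of $G$ on a new circle. Two points have distinct images exactly when both open intervals between them meet $Z$. In particular, the four fixed points of $H$ and $K$ remain distinct, and non-trivial elements of $H$ and $K$ still have one attracting and one repelling fixed point.

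Any element that is not conjugate into $H$ or $K$ is conjugate to some $g=k_1h_1\cdots k_rh_r$, with non-trivial $k_i\in K$ and $h_i\in H$. On the original circle, there are $i\in\{1,3\}$ and $j\in\{2,4\}$ such that
\[
g(\ol{X_1}\cup\ol{X_3})\subset X_i,\qquad g^{-1}(\ol{X_2}\cup\ol{X_4})\subset X_j.
\]
So the fixed points of $g$ lie in $W^+=\bigcap_{n\ge0} g^n(\ol{X_i})$ and $W^-=\bigcap_{n\ge0} g^{-n}(\ol{X_j})$, and $g$ moves all other points from $W^-$ towards $W^+$. Given $w\in G$, for large $n$ the reduced word $wg^n$ ends in $H$, the reduced word $wg^{-n}$ ends in $K$, and both have length at least two. By ping-pong, $w(W^\pm)\subset H(X_1\cup X_3)$. Hence the interior of $W^\pm$ misses $Z$, and $W^\pm$ is collapsed to a point. These two points are distinct, because cut points lie between $W^+$ and $W^-$ on both sides. The new action is therefore hyperbolic-like.

Let $h\in H$ correspond to $x\mapsto2x$. Then $h(q_1)\in X_2$ and $h(q_3)\in X_4$. So the chords $\{q_1,q_3\}$ and $h\{q_1,q_3\}$ are linked, and remain so after the collapse. A geometric partition would place them in the disjoint intervals $U_K$ and $U_H$, which is impossible.
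\end{proof}

\end{document}
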